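# Poisson manifolds that admit no second-order $C^*$-algebraic quantization

Claude

*Autonomous unpublished manuscript*

**Abstract.** A second-order quantization of a Poisson manifold $P$ is a family of continuous, $*$-preserving, asymptotically isometric maps from $C_c^\infty(P)$ into $C^*$-algebras, under which the operator product follows a star product up to $o(\hbar^2)$ in norm. The algebras, the star product and the set of values of $\hbar$ may all be chosen freely. We prove that such a quantization need not exist. Thus there are Poisson manifolds on which no star product is the asymptotic expansion of a deformation by $C^*$-algebras.

We find two obstructions. The first occurs when a symplectic leaf has contracting holonomy and the areas of its spheres vary in all transverse directions. The second is a Maslov sign that no choice of star product can cancel. It occurs on the base of a Hausdorff symplectic groupoid that is prequantizable for every $\hbar$.

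The examples include the dual of a transitive Lie algebroid, an explicit bracket of degree two on $\mathbb R^6$, a homogeneous quadratic bracket on $\mathbb R^8$, and an open set of Poisson structures on a closed five-manifold. Every manifold of dimension at least six carries an example.

## 1 Introduction

Strict quantization, introduced by Rieffel [Rie1], seeks to deform the functions on a Poisson manifold into $C^*$-algebras. Landsman [Lan], with Dirac's condition supplied by Ramazan (see [LR]), did this for the dual of the Lie algebroid of any Lie groupoid. This covers all linear Poisson brackets, and it is a model case for the proposal to quantize a Poisson manifold through its symplectic groupoid [Wei, Haw2].

On the formal side, every Poisson manifold has a star product [Kon]. Rieffel asked what obstructs strict quantization, in particular on the algebra $C_c^\infty(P)$, and whether Kontsevich's ideas carry over to operator algebras [Rie2, Questions 9 and 10].

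The original axioms involve only the first order in $\hbar$, and say little about star products. If self-adjointness is dropped, they can even be met by brackets that violate the Jacobi identity [Li, CT]. Hawkins [Haw1] therefore argued that a quantization should admit an expansion to at least second order. We use the following form of his condition.

> **Definition 1.** Let $I\subseteq\mathbb R\setminus\{0\}$ accumulate at $0$. A *second-order quantization* of a Poisson manifold $P$ on $I$ consists of $C^*$-algebras $\mathfrak A_\hbar$ and continuous linear maps $\mathcal Q_\hbar:C_c^\infty(P)\to\mathfrak A_\hbar$, $\hbar\in I$, such that $\mathcal Q_\hbar(\bar f)=\mathcal Q_\hbar(f)^*$ and, for all $f,g$ as $\hbar\to0$,
> $$\|\mathcal Q_\hbar(f)\|\to\|f\|_\infty, \tag{1}$$
> $$\big\|\mathcal Q_\hbar(f)\mathcal Q_\hbar(g)-\mathcal Q_\hbar\big(fg+\hbar C_1(f,g)+\hbar^2C_2(f,g)\big)\big\|=o(\hbar^2). \tag{2}$$
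> Here $C_1,C_2$ are some bidifferential operators with $i(C_1(f,g)-C_1(g,f))=\{f,g\}$. We call $P$ *unquantizable* if it has no second-order quantization on any $I$.

Continuity refers to the usual topology on test functions. We do not require a continuous field, a trace, or injectivity of $\mathcal Q_\hbar$, and $I$ may be an arbitrarily sparse sequence. Weyl quantization and Berezin–Toeplitz quantization [BMS, Sch] satisfy the definition, with expansions to all orders.

Earlier negative results restrict some additional datum. The sphere has no $SO(3)$-equivariant strict deformation quantization [Rie1], and no second-order quantization on an interval [Haw1]. Fedosov [Fed] obtained integrality conditions on $\hbar$ for a given symplectic star product, under an assumption on traces. To our knowledge, no Poisson manifold was known to be unquantizable.

We give two ways to produce one. Theorem 1 is a geometric criterion, which applies to non-integrable Poisson manifolds. Theorem 2 shows that integrability and prequantizability do not suffice for quantization either. The consequences are collected in the Corollary at the end of section 5. The most explicit example is the real Poisson manifold underlying $\mathbb C^3$ with the holomorphic bracket
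$$\{w,u\}=wu,\qquad \{w,v\}=-wv,\qquad \{v,u\}=w+\lambda(uv-w+1),\qquad \lambda=\tfrac14+i. \tag{3}$$

These results do not exclude quantizations that satisfy only the first-order axioms, or that are defined only on smaller algebras of functions. Nor do they concern convergence of star products in locally convex algebras, as in [BS].

## 2 Symplectic leaves and areas of spheres

We put $X_f=\{f,\cdot\}$. The leaves carry the form $\omega(X_f,X_g)=\{f,g\}$, so that $\{p,q\}=1$ when $\omega=dp\wedge dq$. The flow of a time-dependent Hamiltonian $f_t$ satisfies $\frac d{dt}(a\circ\phi_t)=\{f_t,a\}\circ\phi_t$.

Let $L$ be a leaf of dimension $2n>0$ and codimension $d\ge0$ that is regular, in the sense that the rank is constant near $L$. Around $x\in L$ choose a split chart $(z,y)$ centred at $x$. Here $z=(q,p)$ are Darboux coordinates and $y_1,\dots,y_d$ are Casimirs.

By a *sphere at $x$* we mean a smooth map $\sigma:[0,1]^2\to L$ equal to $x$ near the boundary. We write $c_1(\sigma)$ for the Chern number of $TL$ on $\sigma$. Since the square is simply connected, $\sigma$ lifts to a smooth family $\sigma_y$ of maps into nearby leaves, with $\sigma_0=\sigma$ and $\sigma_y=(0,y)$ near the boundary. Each map $y\mapsto\sigma_y(s,t)$ is a transversal to the foliation. Define
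$$A_\sigma(y)=\int\sigma_y^*\omega .$$
The germ of $A_\sigma$ at $0$ depends only on the class of $\sigma$ in $\pi_2(L,x)$, and is additive in this class. The covectors $dA_\sigma(0)$ form the monodromy group of Crainic and Fernandes [CF2].

A loop $\gamma$ in $L$ at $x$ has a holonomy germ $y\mapsto R(y)$. Attaching $\gamma$ to $\sigma$ as a tail gives a sphere $\gamma\cdot\sigma$ with
$$A_{\gamma\cdot\sigma}=A_\sigma\circ R,\qquad c_1(\gamma\cdot\sigma)=c_1(\sigma). \tag{4}$$

> **Definition 2.** A regular leaf of codimension $d\ge1$ is *obstructing* if
> 1. for some loop $\gamma$, all eigenvalues of $m=R'(0)$ have modulus less than one;
> 2. the covectors $dA_\sigma(0)$ span $(\mathbb R^d)^*$.

This property is witnessed by one loop and finitely many spheres. It therefore survives restriction to an open set containing them. It also survives taking the product with a connected symplectic manifold.

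> **Lemma 1.** For an obstructing leaf, the group $\Lambda=\{dA_\sigma(0)\mid c_1(\sigma)=0\}$ is dense in $(\mathbb R^d)^*$.

By (4), $\Lambda$ contains $dA_\sigma(0)\circ(m-1)$ for every $\sigma$. Since $m-1$ is invertible, $\Lambda$ contains a basis. It is also invariant under $m$, so it contains bases consisting of arbitrarily short vectors. ∎

We next realize a sphere by a homotopy of Hamiltonian flows. This is a local version of the cotangent homotopies of [CF2]. Put $H=\frac12(q_1^2+p_1^2)$.

> **Lemma 2.** Let $\sigma$ be a sphere at $x$. There are a neighbourhood $V$ of $x$ and smooth families $f_{s,t},g_{s,t}$ of real functions on $P$, supported in a fixed compact set, with the following properties. Here $(s,t)\in[0,1]^2$, and $\phi_{s,t}$ is the flow of $t\mapsto f_{s,t}$.
> 1. One has $f_{0,t}=g_{s,0}=g_{s,1}=0$. The function $h=f_{1,t}$ is independent of $t$, and equals $A_\sigma(y)+2\pi cH$ on $V$, where $c=\pm c_1(\sigma)$.
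> 2. The function $F=\partial_sf-\partial_tg+\{g,f\}$ vanishes on $\phi_{s,t}(V)$.
> 3. One has $\phi_{s,t}(x)=\sigma(s,t)$, and at this point $X_g=\partial_s\sigma$ and $X_f=\partial_t\sigma$.

Choose a compatible almost complex structure on the leaves near $L$ that is standard near $x$. At a point $w$, pull $\omega$ back by the leafwise exponential map. Apply Moser's argument, with the radial primitive, to this form and its value at the origin. This gives a symplectic embedding $e_w$ of a ball in the tangent space of the leaf into the leaf. It depends smoothly on $w$ and satisfies $e_w(0)=w$. For $w=(0,y)$ it is $z\mapsto(z,y)$.

Next choose unitary frames $u(s,t,y)$ along $\sigma_y$ that are standard on the three sides $s=0$, $t=0$ and $t=1$. On the side $s=1$ they form a loop in $U(n)$ of degree $\pm c_1(\sigma)$. After a homotopy we may assume that this loop is the flow of $2\pi cH$. On a small product of balls $V'$ around $x$, the maps
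$$\Phi_{s,t}(z,y)=e_{\sigma_y(s,t)}\big(u(s,t,y)z\big)$$
are then Poisson embeddings. They equal the inclusion on the three sides, and the flow of $2\pi cH$ on the fourth.

The derivatives $\partial_t\Phi$ and $\partial_s\Phi$ define leafwise symplectic vector fields on $\Phi_{s,t}(V')$. Let $f$ and $g$ be their Hamiltonians, normalized to vanish at the points $\sigma_y(s,t)$. Equality of mixed derivatives of $\Phi$ shows that $F$ is a Casimir.

Differentiating the normalization gives $\partial_sf+\{g,f\}=0$ and $\partial_tg+\{f,g\}=0$ at $\sigma_y(s,t)$. Hence $F=\{f,g\}$ at this point. If we write $\sigma_y^*\omega=\alpha(s,t,y)\,ds\wedge dt$, this means that $F\circ\Phi=-\alpha$. Put $\bar\alpha=\int_0^1\alpha\,dt$ and
$$\mu=\int_0^s\bar\alpha\,ds',\qquad \nu=t\bar\alpha-\int_0^t\alpha\,dt' .$$
Add $\mu\circ\Phi^{-1}$ to $f$ and $\nu\circ\Phi^{-1}$ to $g$. The Casimirs $y\circ\Phi_{s,t}^{-1}$ are locally independent of $(s,t)$. So this adds $\partial_s\mu-\partial_t\nu=\alpha$ to $F\circ\Phi$, and makes $F$ vanish. The boundary values are now those of item 1.

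Finally, multiply $f$ and $g$ by $\kappa\circ\Phi_{s,t}^{-1}$, where $\kappa\in C_c^\infty(V')$ depends only on $|z|$ and $y$, and equals one on a smaller product of balls $V$. Then $\phi_{s,t}=\Phi_{s,t}$ on $V$, and all claims follow. ∎

## 3 Wave packets and a quantization condition

In this section $P$ is assumed to have a second-order quantization. Fix a sequence in $I$ tending to $0$. By passing to a subsequence, and if necessary to the opposite algebras, we may assume that $\hbar>0$. Represent each $\mathfrak A_\hbar$ faithfully on a Hilbert space.

From now on, operators and vectors are sequences indexed by these values of $\hbar$, and we suppress the index. All limits are taken along a fixed free ultrafilter.

By the Banach–Steinhaus theorem, the maps $\mathcal Q$ and the remainders in (2), divided by $\hbar^2$, are equicontinuous on functions supported in a given compact set. Consequently, the estimates below are uniform over smooth families of test functions with a compact parameter space.

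We first normalize $C_1$. Associativity, (1) and (2) show that the symmetric part of $C_1$ is a Hochschild cocycle, and taking adjoints shows that it is real. By the Hochschild–Kostant–Rosenberg theorem (see [GR]), it equals $D(fg)-fDg-gDf$ for a real differential operator $D$. Replacing $\mathcal Q$ by $\mathcal Q\circ(1+\hbar D)$ preserves (1) and (2), and removes the symmetric part. We then have
$$\mathcal Q(f)\mathcal Q(g)=\mathcal Q\big(fg-\tfrac{i\hbar}2\{f,g\}\big)+O(\hbar^2), \tag{5}$$
$$\tfrac i\hbar[\mathcal Q(f),\mathcal Q(g)]=\mathcal Q\big(\{f,g\}+\hbar\, b(f,g)\big)+o(\hbar), \tag{6}$$
where $b(f,g)=i(C_2(f,g)-C_2(g,f))$ is real on real functions.

The Jordan product of $\mathcal Q(g)$ and $\mathcal Q(k)$ has the form $\mathcal Q(gk+\hbar^2S(g,k))+o(\hbar^2)$. Apply the derivation $\frac i\hbar[\mathcal Q(f),\cdot]$ to this identity and compare the terms of order $\hbar$. This gives the Leibniz rule for $b$. Thus $b$ is a smooth bivector field on all of $P$.

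Let $\mathfrak B$ be the $C^*$-algebra of bounded sequences of operators modulo those tending to zero. By (1) and (5), $\mathcal Q$ induces an injective $*$-homomorphism $C_0(P)\to\mathfrak B$.

> **Definition 3.** A *packet at $x\in P$* is a bounded sequence of vectors $\psi$ such that $\mathcal Q(f)\psi=f(x)\psi+o(1)$ for all $f\in C_c^\infty(P)$.

Say that a real $f\in C_c^\infty(P)$ *peaks at $x$* if $f(x)=1$ and $f<1$ elsewhere. For unit vectors $\psi$, the functional $g\mapsto\lim\langle\psi,\mathcal Q(g)\psi\rangle$ is a positive measure of mass at most one. If it takes the value one on a function peaking at $x$, then it is $\delta_x$, and $\psi$ is a packet at $x$. Since the top of the spectrum of such a $\mathcal Q(f)$ tends to one, unit packets exist at every point.

The next lemma is Egorov's theorem, with its usual proof (cf. [Zwo]).

> **Lemma 3.** Let $f_t$, $0\le t\le1$, be a compactly supported Hamiltonian with flow $\phi_t$. Define unitaries by $i\hbar\dot U_t=\mathcal Q(f_t)U_t$ and $U_0=1$. For $a\in C_c^\infty(P)$ one has
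> $$U_t^*\mathcal Q(a)U_t=\mathcal Q(a\circ\phi_t+\hbar r_t)+o(\hbar),$$
> where $r_t$ is smooth and supported in $\operatorname{supp}(a\circ\phi_t)$.

Put $a_\tau=a\circ\phi_t\circ\phi_\tau^{-1}$, so that $\dot a_\tau+\{f_\tau,a_\tau\}=0$. By (6),
$$\frac d{d\tau}U_\tau^*\mathcal Q(a_\tau)U_\tau=\hbar\,U_\tau^*\mathcal Q\big(b(f_\tau,a_\tau)\big)U_\tau+o(\hbar).$$
Integration gives $U_t^*\mathcal Q(a)U_t=\mathcal Q(a\circ\phi_t)+O(\hbar)$. Applying this weaker statement to the right-hand side and integrating again proves the lemma, with $r_t=\int_0^tb(f_\tau,a_\tau)\circ\phi_\tau\,d\tau$. ∎

> **Proposition 1.** With the notation of Lemma 2, put $\theta=\iint b(g_{s,t},f_{s,t})(\sigma(s,t))\,ds\,dt$. Every packet $\psi$ at $x$ satisfies
> $$e^{i\mathcal Q(h)/\hbar}\psi=e^{i\theta}\psi+o(1).$$

Let $U=U_{s,t}$ be the unitaries associated with $t\mapsto f_{s,t}$, and put $Y=U^*(i\hbar\,\partial_sU-\mathcal Q(g)U)$. Differentiation and (6) give
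$$\partial_tY=U^*\Big(\mathcal Q(\partial_sf-\partial_tg)+\tfrac i\hbar[\mathcal Q(g),\mathcal Q(f)]\Big)U=U^*\mathcal Q\big(F+\hbar\, b(g,f)\big)U+o(\hbar).$$
Take $\chi\in C_c^\infty(V)$ with $\chi(x)=1$, and put $\psi'=\mathcal Q(\chi)\psi=\psi+o(1)$. The supports of $F\circ\phi_{s,t}$ and $\chi$ are disjoint. Lemma 3 and (5) therefore give $U^*\mathcal Q(F)U\psi'=o(\hbar)$, and hence
$$\partial_tY\psi'=\hbar\, b(g,f)(\sigma(s,t))\,\psi'+o(\hbar)$$
uniformly in $(s,t)$.

Now $Y=0$ at $t=0$, and $Y=i\hbar U^*\partial_sU$ at $t=1$. Let $\theta(s)$ be the integral defining $\theta$, taken over $[0,s]\times[0,1]$. We obtain $\partial_s(e^{i\theta(s)}U_{s,1}\psi')=o(1)$, uniformly in $s$. The claim follows because $U_{0,1}=1$ and $U_{1,1}=e^{-i\mathcal Q(h)/\hbar}$. ∎

On an open leaf this yields a condition of the type found by Karasev and Maslov [KM] and by Fedosov [Fed]; for $S^2$ see [Haw1]. We need it only in section 5.

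> **Proposition 2.** Let $L$ be an open leaf, and define a two-form on $L$ by $\beta(X_f,X_g)=b(f,g)$. Then $\beta$ is closed, and every sphere $\sigma$ in $L$ satisfies
> $$\lim\exp\Big(\frac i\hbar\int_\sigma\omega\Big)=(-1)^{c_1(\sigma)}\exp\Big(i\int_\sigma\beta\Big). \tag{7}$$

We evaluate Proposition 1 on a ground state. Let $f$ peak at $x$, with $f=1-\frac12|z|^2$ near $x$. Let $e$ be the top of the spectrum of $\mathcal Q(f)$, and choose unit vectors with $\|(\mathcal Q(f)-e)\psi\|\le\hbar^2$. They form a packet at $x$.

Put $\zeta=(q_1+ip_1)/\sqrt2$ and $a=\mathcal Q(\kappa\zeta)$. Here $\kappa$ is a radial cutoff, equal to one near $x$ and supported where $f$ is quadratic. Then $\{f,\kappa\zeta\}=i\kappa\zeta$ on all of $P$, so $[\mathcal Q(f),a]=\hbar a+O(\hbar^2)$. Hence
$$0\le\langle a\psi,(e-\mathcal Q(f))a\psi\rangle=-\hbar\|a\psi\|^2+O(\hbar^2)\|a\psi\|,$$
which gives $\|a\psi\|\le C\hbar$.

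Let $\chi$ be a radial function with $\chi(x)=1$, supported in the part of $V$ where $\kappa=1$. Since $\{\chi\bar\zeta,\zeta\}(x)=-i$, equation (5) gives
$$\mathcal Q(\chi H)\psi=\mathcal Q(\chi\bar\zeta)a\psi+\tfrac\hbar2\psi+o(\hbar).$$
Also $\mathcal Q(h)\mathcal Q(\chi)=\mathcal Q(h\chi)+O(\hbar^2)$, and $A=A_\sigma$ is a constant. Therefore
$$\lim\hbar^{-1}\|(\mathcal Q(h)-A-\pi c\hbar)\mathcal Q(\chi)\psi\|\le2\pi|c|\,C\,\|\chi\zeta\|_\infty .$$
The same number bounds $\lim\|e^{i\mathcal Q(h)/\hbar}\psi-(-1)^ce^{iA/\hbar}\psi\|$, and it can be made arbitrarily small. By item 3 of Lemma 2 we have $\theta=\int_\sigma\beta$, so (7) follows.

Applied to the boundary of a three-ball, (7) shows that the integral of $d\beta$ over the ball lies in $2\pi\mathbb Z$. It must then vanish for small balls, so $d\beta=0$. ∎

## 4 Contracting holonomy

> **Theorem 1.** A Poisson manifold with an obstructing leaf is unquantizable.

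The idea is as follows. At distance of order $\hbar$ from the leaf, Proposition 1 allows at most one value of $y/\hbar$. Yet (1) provides states far from the leaf, and the holonomy moves them inward by a bounded factor at each step. They cannot cross the forbidden region.

Suppose that $P$ has a second-order quantization and an obstructing leaf through $x_0$. After a linear change of $y$, there is a $\delta>0$ such that $R$ is defined and injective on $|y|\le\delta$, with $R'$ invertible and $\|R'\|\le\rho<1$ there. We may assume that the closure of $B=\{|z|<\delta,\ |y|<\delta\}$ lies in the chart.

Multiply all the $y_i$ by one cutoff $\kappa$, supported in the chart and equal to one on a neighbourhood $B'$ of $\bar B$. We keep the notation $y_i$ for the results. As $\{\kappa,\kappa\}=0$, these functions Poisson commute on all of $P$. Define
$$K_i=\mathcal Q(y_i)/\hbar,\qquad M=\sum_iK_i^2,\qquad |\psi|_K=\|M^{1/2}\psi\|.$$
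By (6),
$$[K_i,K_j]=O(1),\qquad [K_i,\mathcal Q(f)]=O(\hbar)\quad\text{for }f\in C_c^\infty(B'). \tag{8}$$
Call a bounded sequence $\psi$ *tight* if $|\psi|_K$ is bounded. The operators $\mathcal Q(f)$ in (8) preserve tightness.

> **Lemma 4.** There is a bounded function $x\mapsto k(x)\in\mathbb R^d$, defined at those $x\in B$ that carry a tight unit packet, such that every tight packet $\psi$ at $x$ satisfies
> $$e^{itK_i}\psi=e^{itk_i(x)}\psi+o(1)\qquad(t\in\mathbb R). \tag{9}$$

At such a point $y(x)=0$, since $\mathcal Q(y_i)\psi\to0$. Write $\xi K=\sum\xi_iK_i$. By (8),
$$\|K_ie^{i\xi K}\psi\|\le\|K_i\psi\|+C|\xi|\,\|\psi\|. \tag{10}$$

First let $\xi\in\Lambda$. Moving the base point within $\{y=0\}$, we find a sphere at $x$ with $c_1=0$ and area function
$$A(y)=A(0)+\xi y+\sum_i g_i(y)y_i,\qquad g_i(0)=0 .$$
Let $h$ be given by Lemma 2. Let $\chi\in C_c^\infty(B)$ be supported where $h=A(y)$, with $\chi(x)=1$. All Poisson brackets involved vanish, so (5) gives
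$$\mathcal Q(h)\mathcal Q(\chi)-\mathcal Q(\chi)\big(A(0)+\hbar\,\xi K\big)=\hbar\sum_i\mathcal Q(\chi g_i)K_i+O(\hbar^2).$$
Duhamel's formula and (10) now imply
$$\lim\big\|e^{i\mathcal Q(h)/\hbar}\mathcal Q(\chi)\psi-e^{iA(0)/\hbar}\mathcal Q(\chi)e^{i\xi K}\psi\big\|\le C'\sum_i\|\chi g_i\|_\infty ,$$
with $C'$ independent of $\chi$. By (8), $\mathcal Q(\chi)$ commutes with $e^{i\xi K}$ in the limit, so both factors $\mathcal Q(\chi)$ may be omitted. Shrinking the support of $\chi$ and using Proposition 1, we obtain
$$e^{i\xi K}\psi=\lambda(\xi)\psi+o(1), \tag{11}$$
where $\lambda(\xi)=\lim e^{i\theta-iA(0)/\hbar}$ does not depend on $\psi$.

By (10) and Duhamel's formula, $\xi\mapsto e^{i\xi K}\psi$ is locally Lipschitz, uniformly in $\hbar$. Since $\Lambda$ is dense, (11) extends to all $\xi$, with $\lambda$ continuous. On each coordinate axis $\lambda$ is a character, which proves (9).

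The estimate $|\langle\psi,(e^{itK_i}-1-itK_i)\psi\rangle|\le\frac12t^2\|K_i\psi\|^2$ shows that $k_i(x)=\lim\langle\psi,K_i\psi\rangle$ for every tight unit packet at $x$.

It remains to bound $k$. Two points $x,x'$ of $B\cap\{y=0\}$ are joined by the time-one flow of a function $f$ that is linear in $z$ on $B$ and cut off inside $B'$. These functions can be taken from a bounded finite-dimensional family. By (8), $U=e^{-i\mathcal Q(f)/\hbar}$ satisfies $\lim\|[K_i,U]\|\le C''$, independently of $x,x'$. By Lemma 3 it maps tight packets at $x$ to tight packets at $x'$. Hence $|k_i(x)-k_i(x')|\le C''$. ∎

Fix $\Gamma>1$ with $\Gamma-1>|k(x)|^2$ for all $x$ at which $k$ is defined. Let $E$ be the spectral projection of $M$ for $(\Gamma,\infty)$.

> **Lemma 5.** If $\eta$ is tight and $\chi\in C_c^\infty(B)$, then $E\mathcal Q(\chi)\eta\to0$.

Since $\mathcal Q(\chi)\eta$ is tight, its component in the spectral subspace $M>\Gamma'$ has norm at most $C/\sqrt{\Gamma'}$. Let $G\ge0$ be a continuous function, equal to one on $[\Gamma,\Gamma']$ and supported in $[\Gamma-1,\Gamma'+1]$. It suffices to prove that $G(M)\mathcal Q(\chi)\to0$ for each $\Gamma'$.

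By (8) and $\|K_i(1+M)^{-1}\|\le1$, the class of $(1+M)^{-1}$ in $\mathfrak B$ commutes with $C_0(B)$. Hence so does the class of $G(M)$. Suppose that $G(M)\mathcal Q(\chi)\not\to0$. Then the commutative algebra generated by $G(M)$ and $C_0(B)$ has a character that takes a value $g>0$ on $G(M)$ and restricts to evaluation at some $x\in B$.

Let $f\in C_c^\infty(B)$ peak at $x$. The element $(G(M)-g)^2+(\mathcal Q(f)-1)^2$ is not invertible in $\mathfrak B$. So there is a unit packet $\psi$ at $x$ with $G(M)\psi=g\psi+o(1)$. Changing $\psi$ by $o(1)$, we may assume that it lies in the spectral subspace $\Gamma-1\le M\le\Gamma'+1$. In particular, it is tight.

With $c_{ij}=[K_i,K_j]=O(1)$, we have
$$\|M\psi\|^2=\sum_{i,j}\Big(\|K_jK_i\psi\|^2+\langle K_i\psi,(c_{ij}K_j+K_jc_{ij})\psi\rangle\Big).$$
Thus $\sum\|K_jK_i\psi\|^2\le C+C\sum\|K_jK_i\psi\|$, and $K_i^2\psi$ is bounded. It follows that $\|(e^{itK_i}-1-itK_i)\psi\|\le Ct^2$. Letting $t\to0$ in (9) gives $K_i\psi=k_i(x)\psi+o(1)$. But then $|k(x)|^2=\lim\langle\psi,M\psi\rangle\ge\Gamma-1$, contrary to the choice of $\Gamma$. ∎

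We now prove Theorem 1. Choose $\chi_0\in C_c^\infty(B)$ with $0\le\chi_0\le1$ and $\chi_0=1$ near $x_0$. For each $\hbar$ define
$$r=\inf\big\{|\psi|_K\ \big|\ E\psi=\psi,\ \|\psi\|\le1,\ \|\mathcal Q(\chi_0)\psi\|\ge\tfrac12\big\}. \tag{12}$$

The set in (12) is nonempty along the ultrafilter. Indeed, let $\psi$ be a unit packet at a point where $\chi_0=1$ and some $y_i\ne0$. Since $(1-E)\mathcal Q(y_i)=O(\hbar)$, we have $(1-E)\psi\to0$, so $E\psi$ qualifies.

Clearly $r>0$. Fix $\psi$ as in (12) with $|\psi|_K\le2r$. Then $r\to\infty$. For otherwise $\eta=\mathcal Q(\chi_0)\psi$ would be tight, and Lemma 5 would give $\|\eta\|^2=\langle\psi,E\mathcal Q(\chi_0)\eta\rangle\to0$. We shall construct a competitor in (12) that does better than $r$.

Given a point $(z,y)$ in $\operatorname{supp}\chi_0$, follow its leaf to $(0,y)$, and then follow the lifts of $\gamma$ a large number $N$ of times. This path is a trajectory of a compactly supported time-dependent Hamiltonian. Its time-one flow $\phi$ satisfies $y\circ\phi=R^N\circ y$ near the given point. For $N$ large there is therefore a neighbourhood $O\subset B$ of that point on which
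$$\chi_0\circ\phi=1,\qquad y\circ\phi=Ty,\qquad y=T'(y\circ\phi),\qquad \|T\|\le\tfrac18 . \tag{13}$$
Here $T$ and $T'$ are smooth matrix-valued functions. One may take $T=\int_0^1(R^N)'(ty)\,dt$. The matrix $T'$ exists because $T$ is invertible near $y=0$, while $R^N(y)\ne0$ for $y\ne0$.

Cover $\operatorname{supp}\chi_0$ by finitely many such sets $O_j$. Choose real $\chi_j\in C_c^\infty(O_j)$ with $\chi_0^2\le\sum_{j\ge1}\chi_j^2\le1$, and put $\psi_j=\mathcal Q(\chi_j)\psi$. By (8) and positivity in $\mathfrak B$,
$$\lim\sum_j\|\psi_j\|^2\ge\tfrac14,\qquad \lim r^{-2}\sum_j|\psi_j|_K^2\le4 .$$
So for some $j$ we have $a:=\lim\|\psi_j\|>0$ and $\lim|\psi_j|_K/r\le4a$. Let $U$ be the unitary of Lemma 3 for the corresponding flow $\phi$, and put $\psi'=U\psi_j$. Take $\tilde\chi\in C_c^\infty(O_j)$ with values in $[0,1]$, equal to one on $\operatorname{supp}\chi_j$.

Lemma 3, (5) and (13) give
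$$\mathcal Q(\chi_0)\psi'=\psi'+o(1),\qquad K_i\psi'=U\sum_l\mathcal Q(\tilde\chi T_{il})K_l\psi_j+O(1).$$
A $*$-homomorphism is contractive on matrices, and $r\to\infty$. Hence $\lim|\psi'|_K/r\le a/2$.

Finally, we show that $\eta=(1-E)\psi'$ tends to zero. This sequence is tight. So is $\eta'=\mathcal Q(\tilde\chi)U^*\eta$, because the third relation in (13) gives
$$K_i\eta'=\sum_l\mathcal Q(\tilde\chi T'_{il})U^*K_l\eta+O(1).$$
By Lemma 5,
$$\|\eta\|^2=\langle\psi',\eta\rangle=\langle\psi,E\mathcal Q(\chi_j)\eta'\rangle+o(1)\to0 .$$

Consequently $\psi''=E\psi'/\|\psi'\|$ satisfies the constraints in (12) along the ultrafilter. Since $E$ commutes with $M$, we have $\lim|\psi''|_K/r\le\frac12$. This contradicts the definition of $r$. ∎

## 5 A prequantizable symplectic groupoid with unquantizable base

The monodromy group of an obstructing leaf is not discrete, so the manifolds in Theorem 1 are not integrable [CF2]. We now show that quantization can fail even when the symplectic groupoid exists and has no periods.

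> **Theorem 2.** There is an unquantizable Poisson manifold $P$ of dimension $14$ whose source-simply connected symplectic groupoid $\Sigma(P)$ exists and is Hausdorff. The symplectic form $\Omega$ of $\Sigma(P)$ is the differential of a multiplicative one-form. In particular, $(\Sigma(P),\Omega/\hbar)$ is prequantizable in the sense of [WX] for every $\hbar\ne0$.

We construct an exact open leaf containing a sphere with odd Chern number. By (7), the period of $\beta$ on this sphere must be nonzero. The smoothness of $b$ across the singular leaves will force the same period to vanish.

*The base space.* Let $Z$ be the quotient of $\mathbb{CP}^1\times\mathbb R$ by $(\zeta,s)\sim(\bar\zeta,s+1)$. Complex conjugation also acts on the tautological line bundle, which therefore descends to a Euclidean plane bundle over $Z$. Let $S$ be a closed oriented surface of genus two, and let $W$ be the pull-back of this bundle to $X=S\times Z$. The unit vectors of the flat line bundle $\ell=\wedge^2W$ form the connected double cover
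$$\tilde X=S\times\mathbb{CP}^1\times\mathbb R/2\mathbb Z .$$

Let $S_0\subset X$ be the graph of a smooth map $S\to\mathbb{CP}^1\times\{0\}$ of degree one. Its two lifts $S_{\pm1}\subset\tilde X$ are graphs of maps of degrees $\pm1$. If $\sigma$ denotes the factor $\mathbb{CP}^1$, then
$$[S_1]-[S_{-1}]=2[\sigma]\quad\text{in }H_2(\tilde X). \tag{14}$$

By Milnor's theorem [Mil], an oriented plane bundle over a closed surface of genus $g\ge1$ has a flat $SL_2(\mathbb R)$-connection if its Euler number has absolute value less than $g$. This applies to $W|_{S_0}$, whose Euler number is $-1$. Extend such a connection to a connection $\nabla$ on $W$ that induces the flat connection on $\ell$ and is itself flat over a tubular neighbourhood $X_0$ of $S_0$.

*The Poisson structure.* Consider the total space of $T^*X\oplus W\oplus\ell\oplus\mathbb R$, with base variable $q$ and fibre variables $(p,v,t,u)$. Define open subsets
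$$L=\{t\ne0\},\qquad P_0=\{q\in X_0\},\qquad P=L\cup P_0 .$$
On $L$ put
$$\omega=d\Big(p\,dq+\frac{v\wedge\nabla v}{2t}+u\,\frac{dt}t\Big).$$
In a local frame of $W$ of unit area, the connection matrix can be absorbed in a shift $p\mapsto p'$ that is quadratic in $v$. With $\hat v=|t|^{-1/2}v$ we find
$$\omega=dp'\wedge dq+\operatorname{sgn}(t)\,d\hat v_1\wedge d\hat v_2+du\wedge d\log|t| . \tag{15}$$
So $\omega$ is symplectic. Over $X_0$ we may use flat frames, in which $p'=p$. The nonzero brackets are then
$$\{p_i,q_j\}=\delta_{ij},\qquad\{v_1,v_2\}=t,\qquad\{u,t\}=t,\qquad\{u,v_i\}=\tfrac12v_i. \tag{16}$$
These extend smoothly across $t=0$. Thus $P$ is a Poisson manifold with a dense open leaf $L$, which deformation retracts onto $\tilde X=\{p=v=u=0,\ |t|=1\}$.

*Unquantizability.* By (15), $TL|_\sigma$ is the symplectic direct sum of $TX\oplus T^*X$, of $W$ and of a trivial plane. The first summand has a Lagrangian subbundle, so its Chern number is zero. Hence $c_1(\sigma)=\pm1$. If $P$ had a second-order quantization, then exactness of $\omega$ and (7) would give
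$$\int_\sigma\beta\in\pi+2\pi\mathbb Z. \tag{17}$$

Trivialize $\ell$ over $X_0$. For $t\in[-1,1]$ let $S_t\subset P_0$ be the copy of $S_0$ with fibre coordinates $(0,0,t,0)$. By (16), $X_{p_i}=\partial/\partial q_i$. So for $t\ne0$,
$$\int_{S_t}\beta=\int_{S_0}\sum_{i<j}b(p_i,p_j)(q,0,0,t,0)\,dq_i\wedge dq_j .$$
The left-hand side is constant for $t>0$ and for $t<0$, because $\beta$ is closed. The right-hand side is continuous at $t=0$, because $b$ is smooth on $P$. Thus $\beta$ has the same integral over $S_1$ and $S_{-1}$. By (14) we get $\int_\sigma\beta=0$, which contradicts (17).

*The groupoid.* A Lie algebroid whose anchor is injective on a dense open set is integrable [Deb, CF1]. So $\Sigma(P)$ exists. It consists of cotangent paths modulo cotangent homotopies, each of which stays within one leaf [CF2]. Over $L$ it is the fundamental groupoid of $L$, which is Hausdorff.

By (16), $P_0$ is the dual of the semidirect product of $TX_0$ with a flat bundle of four-dimensional Lie algebras. This algebroid is integrated by the semidirect product $\mathsf G$ of the fundamental groupoid of $X_0$ with the associated flat bundle of simply connected Lie groups. The groupoid $\mathsf G$ is Hausdorff and source-simply connected. Hence $\Sigma(P_0)=T^*\mathsf G$ [CDW] is Hausdorff.

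The natural map $\Sigma(P_0)\to\Sigma(P)$ is a local diffeomorphism. It is bijective over $\{t=0\}$, since this is a union of leaves of $P$ contained in $P_0$. It is also injective over $L\cap P_0$. Indeed, the two components of this set retract onto $S_{\pm1}$, and the projection $L\to S$ shows that their fundamental groups inject into $\pi_1(L)$.

So $\Sigma(P_0)$ and $\Sigma(P)|_L$ are open Hausdorff subsets of $\Sigma(P)$, and each source fibre lies in one of them. Arrows with different sources are separated by the source map. Hence $\Sigma(P)$ is Hausdorff.

Finally, dilating all fibre variables by $e^s$ multiplies $\omega$ by $e^s$. These dilations integrate to a one-parameter group of automorphisms of $\Sigma(P)$ that multiplies $\Omega$ by $e^s$. Its generator $\mathcal Z$ is a multiplicative vector field, and $\Omega=d(\iota_{\mathcal Z}\Omega)$. ∎

Combining Theorem 2 with Theorem 1, applied to the examples in the next section, we obtain our main result.

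> **Corollary 1.** Unquantizable Poisson structures occur in each of the following classes.
> 1. Duals of transitive Lie algebroids.
> 2. Polynomial brackets of degree two on $\mathbb R^6$, and homogeneous quadratic brackets on $\mathbb R^8$. In the latter case every neighbourhood of the origin is unquantizable.
> 3. Regular Poisson structures on a closed five-manifold. Here they contain a nonempty $C^2$-open subset of the space of all Poisson structures.
> 4. Compactly supported Poisson structures on any given manifold of dimension at least six.
> 5. Bases of Hausdorff symplectic groupoids that are prequantizable for every $\hbar$.

## 6 Examples

In each example we exhibit an obstructing leaf.

**Example 1.** *A monopole and a charge that depends on the path.*

Remove from $\mathbb R^3$ an axis and a point $o$ off the axis. Let $N$ be the product of the result with $\mathbb R^{k-3}$, where $k\ge3$. Let $\varphi$ be the angle around the axis, with $\varphi(o)=0$.

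Choose a two-form on $S^2$ of integral one, supported near the direction that points from $o$ away from the axis. Let $\mathsf F_0$ be its pull-back under radial projection from $o$. On its support we take $|\varphi|<\pi/2$, and we put $\mathsf F=e^{-\varphi}\mathsf F_0$. On $T^*N\times\mathbb R$, with last coordinate $\varepsilon$, define
$$\{p_i,q_j\}=\delta_{ij},\qquad\{p_i,\varepsilon\}=\varepsilon\,\partial_i\varphi,\qquad\{p_i,p_j\}=-\varepsilon\,\mathsf F_{ij},$$
the other brackets of coordinates being zero.

Locally $y=\varepsilon e^{-\varphi}$ is a Casimir, and its level sets carry the closed form $dp\wedge dq+\varepsilon\mathsf F$. So the bracket is Poisson. It is fibrewise linear, and corresponds to a transitive Lie algebroid structure on $TN\oplus\mathbb R$. This is a twisted form of the construction of Almeida and Molino [AM].

In the leaf $\varepsilon=0$, a suitably oriented loop around the axis has holonomy $y\mapsto e^{-2\pi}y$. A small sphere around $o$ has $A(y)=y$. Hence the leaf is obstructing. Physically, Dirac's quantization of charge is incompatible with a charge that is rescaled on going around a loop.

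**Example 2.** *Quadratic brackets.*

The bracket (3) satisfies the Jacobi identity by direct computation. If $\Pi$ is the corresponding holomorphic bivector, we equip $\mathbb R^6$ with $\Pi+\bar\Pi$. Where $w\ne0$, write $w=e^\tau$. Then
$$y=(uv-w+1)e^{-\lambda\tau}$$
is a local complex Casimir. Where also $u\neq0$, the leaves carry the form $2\operatorname{Re}(d\tau\wedge du/u)$.

On $L=\{w=1+uv\ne0\}$ we have $\{v,u\}=w\ne0$. So $L$ is a regular leaf of real codimension two. Take $(u,v,w)=(0,0,1)$ as base point. A loop in $L$ along which $\tau$ increases by $2\pi i$ has holonomy
$$y\mapsto my,\qquad m=e^{2\pi i\lambda}=ie^{-2\pi}.$$

The nearby leaves are given by $uv=G_y(\tau)$, where $G_y(\tau)=e^\tau-1+ye^{\lambda\tau}$. This function has simple zeros
$$\tau_0=-y+O(y^2),\qquad\tau_1=2\pi i-my+O(y^2).$$
Over the segment from $\tau_0$ to $\tau_1$, the circles $\{uv=G_y(\tau),\ |u|=|v|\}$ sweep out a sphere, which depends smoothly on small $y$. With a suitable orientation, the integral of $d\tau\wedge du/u$ over it is $2\pi i(\tau_1-\tau_0)$. Hence
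$$A(y)=-8\pi^2-4\pi\operatorname{Im}\big((1-m)y\big)+O(|y|^2).$$
Since $m$ is not real, $dA(0)$ and $dA(0)\circ m$ are linearly independent. By (4), $L$ is obstructing. The same argument works whenever $\operatorname{Im}\lambda\ne0$ and $2\operatorname{Re}\lambda\notin\mathbb Z$, after reversing the loop if necessary.

For a homogeneous example, write the real bracket as $\{x_i,x_j\}=\Pi_{ij}(x)$. On $\mathbb R^8$, with coordinates $(X_1,\dots,X_6,s,t)$, put
$$\{X_i,X_j\}=s^2\Pi_{ij}(X/s),\qquad\{X_i,s\}=0,\qquad\{X_i,t\}=X_it,\qquad\{s,t\}=st .$$
These are homogeneous quadratic polynomials. Where $st\neq0$, the substitution $x=X/s$ identifies the bracket with the product of (3) and a symplectic surface. So it is Poisson and has an obstructing leaf.

Dilations preserve a homogeneous quadratic bracket. They move the loop and spheres into any neighbourhood of the origin, so every such neighbourhood is unquantizable.

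**Example 3.** *An open set of Poisson structures.*

Choose a diffeomorphism of the circle with a hyperbolic fixed point $y=0$. Suspend it along one factor of the symplectic torus $T^4$. This gives a closed regular Poisson five-manifold.

Over a Darboux ball $D\subset T^4$ the structure is the product $D\times S^1$. Let $a$ be a small positive function on $S^1$ with $a'(0)\ne0$. Blow up each $D\times\{y\}$ symplectically, by removing $\{|z|^2<a(y)\}$ and collapsing the Hopf circles in its boundary. This is a smooth family of symplectic cuts, so the result is again a closed regular Poisson manifold. The exceptional spheres have area $\pi a(y)$, and the holonomy is unchanged. The leaf $y=0$ is therefore obstructing.

A $C^2$-close Poisson structure still has rank four, and its foliation is close to the original one. Pull this foliation back by the original families of lifts of the loop and the sphere. These are maps from $[0,1]\times J$ and $[0,1]^2\times J$, for an interval $J$ around $0$. The leaves through a smaller closed interval $J'$ around $0$ remain graphs.

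Thus the perturbed holonomy and area function are $C^1$-close to $R$ and $A$ on $J'$. The holonomy is still a contraction of $J'$ into itself, and the area still has nonzero derivative. The leaf through the new fixed point is obstructing.

**Example 4.** *Arbitrary manifolds.*

It suffices to find compactly supported examples on $\mathbb R^n$ for $n\ge6$, since these can be placed in a chart and extended by zero.

For even $n$, take the product of (3) with a symplectic vector space. A Poisson structure with polynomial coefficients of degree at most two can be modified outside any given ball so as to have compact support [CM]. Choose the ball to contain the loop and spheres.

For $n=2k+1\ge7$, start from Example 1. Let $\chi\in C_c^\infty(N)$ equal one near the loop and sphere, and use $\xi=\chi\cdot(p,\varepsilon)$ as fibre coordinates where $\chi\ne0$. In these coordinates the structure functions are smooth and vanish outside $\operatorname{supp}\chi$. We obtain a fibrewise linear Poisson structure on $\mathbb R^k\times\mathbb R^{k+1}$, supported over a compact subset of $\mathbb R^k$.

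Pull it back by a radial diffeomorphism from the open unit ball onto the fibre, given by $|\xi|=\exp(1/(1-r))$ near $r=1$. The bivector is homogeneous of degree $-1$ in $\xi$, so its pull-back vanishes to infinite order at $r=1$. Its extension by zero has compact support and an obstructing leaf.
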